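# Counting Subgraphs in Time $n^{o(k)}$

Claude

*Autonomous unpublished manuscript*

**Abstract**

Given a $k$-vertex pattern $F$ and an $n$-vertex host $G$, the #SUBGRAPH ISOMORPHISM problem asks for the number of copies of $F$ in $G$. For patterns of treewidth $t$, Fomin, Lokshtanov, Raman, Rao and Saurabh [*arXiv, 2009*] solved it in time $\binom{n}{k/2}n^{O(t\log k)}$. Later algorithms lowered the exponent of $n$, most recently to $7m/48+o(m)$ for patterns with $m$ edges [*Gaspers, 2026*]. In all of them it is linear in the size of the pattern, even for paths.

We make the exponent sublinear. Write $\eta(x)=\sqrt{\log\log x/\log x}$. We give a deterministic algorithm that counts the copies of $F$ exactly, in time $n^{O(k\,\eta(k/t))}$ and polynomial space. This is $n^{o(k)}$ whenever $t=o(k)$. For $t\le\sqrt k$ we also obtain time $\binom nk^{o(1)}$ as soon as both $k$ and $n/k$ tend to infinity. Patterns with $m$ edges and no isolated vertices are counted in time $n^{O(m\,\eta(m))}$, whatever their treewidth. For patterns glued from sparse pieces, we reduce the $O^*(2^k(nt)^t)$ bound of Fomin et al. for finding a copy to $2^kn^{o(t)}$. The algorithms reduce to a large-alphabet form of the summation problem behind the recent refutation of the Exponential Time Hypothesis, for which we include a full proof.

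## 1 Introduction

We study the problems of finding and counting copies of a $k$-vertex graph $F$ in an $n$-vertex graph $G$. The decision problem is called SUBGRAPH ISOMORPHISM, and the counting problem is called #SUBGRAPH ISOMORPHISM. Our starting point is the work of Fomin, Lokshtanov, Raman, Rao and Saurabh [12] on patterns of treewidth at most $t$. They find a copy in randomized time $O^*(2^k(nt)^t)$, where $O^*$ suppresses polynomial factors. They count all copies in time $\binom n{k/2}n^{O(t\log k)}$, and pay a further factor $2^k$ to work in polynomial space.

Counting is the harder task. Flum and Grohe [11] proved that it is #W[1]-hard already for paths, so the question is how slowly the exponent of $n$ can grow with $k$. The exponent $k/2$ in [12] comes from the meet-in-the-middle method of Björklund, Husfeldt, Kaski and Koivisto [4]. Björklund, Kaski and Kowalik [6] used fast matrix multiplication to reach $0.455k+2p+O(1)$ for patterns of pathwidth $p$. Curticapean, Dell and Marx [9] obtained time $m^{O(m)}n^{0.174m+o(m)}$ for patterns with $m$ edges, and Bonnet et al. [7] lowered the constant to $23/135$ for paths and cycles. The best bound that we know in terms of $m$ is $m^{O(m)}n^{7m/48+o(m)}$, due to Gaspers [13, Theorem 11.5]. Each of these results improves the constant in a linear exponent.

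Our main result, Theorem 2, replaces the constant by a quantity that tends to zero. It counts the copies of $F$ deterministically, in polynomial space and in time
$$n^{O\left(k\sqrt{\log\log(k/t)/\log(k/t)}\right)}.$$
In particular, paths, cycles, matchings and trees on $k$ vertices can be counted in time $n^{o(k)}$. The bound hides no extra factor depending on $k$. When $k$ is close to $n$, however, $\binom n{k/2}$ is far smaller than $n^{k/2}$. Theorem 3 covers this range. For $t\le\sqrt k$ it gives time $\binom nk^{o(1)}$ provided that $k$ and $n/k$ grow, whereas $\binom n{k/2}\ge\binom nk^{1/2}$. Theorem 4 drops the restriction on treewidth and replaces the exponent $7m/48+o(m)$ by $O(m\sqrt{\log\log m/\log m})$.

For the decision problem our improvement is more limited. Theorem 5 keeps the factor $2^k$ of [12] and lowers $n^t$ to $n^{o(t)}$ when $F$ has a tree decomposition with sparse bags. For example, it suffices that every block of $F$ has $O(t)$ edges. We do not improve the factor $2^k$ for fixed $t$. That factor has recently been reduced to $2^{o(k)}$ for undirected paths [1], but for directed paths even $(2-\varepsilon)^k$ is open [14].

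The common tool is a sum over the entries of a square array, with one weight function for each row and one for each column. We call it a *grid sum*. It is the bipartite form of the *clique sum* in [8], one of the two recent refutations [8, 17] of the Exponential Time Hypothesis. The discovery that such sums can be computed in subexponential time belongs to those papers, which we know through the accounts in [15, 16].

The version stated in [15, Theorem 2.2] is a decision algorithm for $N$ Boolean variables, with constraints that read at most $N^{9/10}$ of them and are computable in time $N^{O(1)}$. We need weighted counting with a number of constraints that stays bounded as $n$ grows. Section 3 therefore proves the required statement from scratch. Its rate is weaker than the one in [15] by the square root of a double logarithm. We claim no novelty for that section, and its proof may well overlap with those of [8, 17]. It interpolates parity near the mean, as Alman and Williams [2] do, and it uses partial swaps, which also occur in work on hypercliques [10].

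Our contribution is the application to subgraphs. As in the Set Cover algorithm of Koana, Kumabe and Nederlof [15], rows choose sets and columns inspect parts of the universe. For exact counting, every embedding must be counted once and every column must stay short, even if the embedding is concentrated in a small part of $G$. We achieve this by cutting the host at the quantiles of the embedding itself.

## 2 Preliminaries

Graphs are simple and undirected, logarithms are binary, and $[q]=\{1,\dots,q\}$. We take $V(G)=[n]$ and assume $2\le k\le n$ and $1\le t\le k$. Put $\eta(x)=\sqrt{\log\log x/\log x}$ for $x\ge16$, and $\eta(x)=1$ for $1\le x<16$. This function is nonincreasing. For every fixed $c>0$ we have $\eta(\lfloor x^c\rfloor)=\Theta(\eta(x))$ and $x^{-c}=O(\eta(x))$.

Items of size at most $a$ and total size at most $A$ can be divided into $q$ groups, each of total size at most $A/q+a$. To do so, always add the next item to a lightest group. We call this *greedy packing*.

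**Homomorphisms:** A homomorphism from $F$ to $G$ is a map $V(F)\to V(G)$ that sends edges to edges. Let $\operatorname{inj}(F,G)$ be the number of injective homomorphisms. The number of copies of $F$ in $G$ is $\operatorname{inj}(F,G)/\operatorname{inj}(F,F)$.

**Treewidth:** We use the usual notions of tree decomposition and treewidth, together with two standard facts. Their proofs are in the appendix.

**Proposition 1** (Folklore). *Let $F$ have $k$ vertices and treewidth at most $t$, and let $q\ge2$ be an integer. In time $k^{O(qt)}$ and polynomial space one can find a set $S$ of at most $q(t+1)$ vertices such that every component of $F-S$ has at most $k/q$ vertices.*

**Proposition 2** (cf. [3]). *Let $F'$ have treewidth at most $t$, let $X\subseteq V(G)$ satisfy $|X|=|V(F')|\le k$, and let each vertex of $F'$ have a list of permitted images. The bijective homomorphisms from $F'$ to $G[X]$ that respect the lists can be counted in polynomial space and in time $\min\{k^{|X|},\,2^{|X|}k^{O(t\log k)}\}\cdot n^{O(1)}$.*

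**Grid Sums:** A grid sum of *order* $q$ has a $q\times q$ array of *cells*. Cell $(u,v)$ holds a string $x_{uv}\in\{0,1\}^{\lambda_{uv}}$, where $\lambda_{uv}\ge0$ is its *length*. Every row $u$ has a function $f_u$, and every column $v$ has a function $g_v$. The value of the grid sum is
$$Z=\sum_x\ \prod_{u=1}^q f_u(x_{u1},\dots,x_{uq})\prod_{v=1}^q g_v(x_{1v},\dots,x_{qv}).$$
The functions are given by procedures that evaluate them. The length of a row or column is the sum of the lengths of its cells. The *weight* of the grid sum is
$$W=q\Big(\sum_{u,v}\lambda_{uv}^2\Big)^{1/2}.$$
By the Cauchy–Schwarz inequality, all cells together have length at most $W$, and every row and column has length at most $W/\sqrt q$.

## 3 Algorithm for Grid Sums

In this section we evaluate a grid sum by repeatedly halving its order. Each step produces a short list of terms. Every term either falls apart into two independent grid sums once a few bits are fixed, or is itself a grid sum of smaller weight. We begin with the identity that produces the terms.

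Fix $\ell\ge1$. Call the elements of $A=\{0,1\}^\ell$ *digits*, and order them lexicographically. For $I\subseteq[p]$, let $\sigma_I$ be the permutation of $A^p\times A^p$ that acts on $(x,y)$ by exchanging $x_i$ and $y_i$ for all $i\in I$. We identify $\sigma_I$ with its permutation matrix. When $p=j=0$, we read $j^2/p$ as $0$.

**Lemma 1.** *Over a prime field with more than $\max\{2,p\}$ elements, the identity matrix indexed by $A^p\times A^p$ is a sum $E_0+\dots+E_p$ in which every $E_j$ has both of the following forms.*

*(a) $E_j=\sum_{I\subseteq[p],\,|I|\le j}c_{j,I}\,\sigma_{[p]\setminus I}$.*

*(b) $E_j=P\,\Gamma_jP^{-1}$, where $\Gamma_j$ is diagonal and vanishes outside a set $\Omega_j$ of at most $2^{2\ell p+1-j^2/(2p)}$ indices.*

*Membership in $\Omega_j$ and the entries of $P$, $P^{-1}$ and $\Gamma_j$ are computable in polynomial time. Each $c_{j,I}$ is computable in polynomial space and in time $2^p$ times a polynomial.*

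*Proof.* The case $p=0$ is trivial, so let $p\ge1$. Let $e_{ab}$ be the standard basis vectors indexed by $A\times A$. Let $P_1$ be the matrix whose column $(a,b)$ is
$$e_{aa}\ \text{ if }a=b,\qquad e_{ab}+e_{ba}\ \text{ if }a<b,\qquad e_{ab}-e_{ba}\ \text{ if }a>b.$$
It consists of invertible blocks of size one and two. Column $(a,b)$ is an eigenvector for the exchange of the two digits. The eigenvalue is $-1$ if $a>b$ and $1$ otherwise. Put
$$P=P_1^{\otimes p},\qquad H=\sum_{i=1}^p\frac{\mathrm{Id}-\sigma_{\{i\}}}2,\qquad h(x,y)=|\{i:x_i>y_i\}|.$$
Column $(x,y)$ of $P$ is then an eigenvector of $H$ with eigenvalue $h(x,y)$, and of $\sigma_{[p]}$ with eigenvalue $(-1)^{h(x,y)}$.

For uniformly random $(x,y)$, the integer $h(x,y)$ is a sum of $p$ independent indicator variables. Let $\mu$ be its mean. List $0,\dots,p$ as $a_0,\dots,a_p$ by nondecreasing distance from $\mu$. The $j+1$ distinct integers $a_0,\dots,a_j$ all lie within $|a_j-\mu|$ of $\mu$, so $|a_j-\mu|\ge j/2$.

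Let $N_j(z)=\prod_{i<j}(z-a_i)$. The $a_i$ are distinct in the field. Newton interpolation therefore gives scalars $\gamma_j$ such that $\sum_{j=0}^p\gamma_jN_j(z)=(-1)^z$ for $z=0,\dots,p$. Define
$$E_j=\gamma_j\,\sigma_{[p]}\,N_j(H).$$
Comparing eigenvalues shows that $\sum_j\gamma_jN_j(H)=\sigma_{[p]}$. Hence $\sum_jE_j=\sigma_{[p]}^2=\mathrm{Id}$.

The matrix $N_j(H)$ is a polynomial of degree $j$ in the commuting involutions $\sigma_{\{i\}}$. It is thus a linear combination of the $\sigma_I$ with $|I|\le j$. Since $\sigma_{[p]}\sigma_I=\sigma_{[p]\setminus I}$, this proves (a). Fourier inversion gives the coefficients:
$$c_{j,I}=\gamma_j\,2^{-p}\sum_{J\subseteq[p]}(-1)^{|I\cap J|}N_j(|J|).$$

For (b), the diagonal entry of $\Gamma_j$ at $(x,y)$ is $\gamma_j(-1)^hN_j(h)$, where $h=h(x,y)$. Let $\Omega_j$ consist of the pairs with $h\notin\{a_0,\dots,a_{j-1}\}$. All these pairs satisfy $|h-\mu|\ge j/2$. By Hoeffding's inequality, they form a fraction at most $2e^{-j^2/(2p)}$ of the $2^{2\ell p}$ pairs. □

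**Lemma 2.** *Let $Z$ be a grid sum of even order $q$ and weight $W$, over a prime field with more than $\max\{2,W\}$ elements. Then $Z$ is a sum of at most $(W+1)^{q^2}$ terms. Each term comes with a number $\rho\ge0$ and has both of the following forms.*

*(Split) It is a linear combination of at most $2^{3\rho+W2^{-\ell}+\ell q^2}$ products $Z^0Z^1$, where $Z^0$ and $Z^1$ are grid sums of order $q/2$ and weight at most $W/\sqrt2$.*

*(Merge) It is a single grid sum of order $q/2$, whose weight $W'$ satisfies*
$$W'^2\le W^2-\frac{\rho^2}{2\ell}+\frac{q^2W}2.$$

*Proof.* Index the rows by pairs $(u,a)$ and the columns by pairs $(v,b)$, where $u,v\in[q/2]$ and $a,b\in\{0,1\}$. Call the second coordinate the *layer*. The array consists of $q^2/4$ blocks $e=(u,v)$ of four cells each. Let $\lambda^e_{ab}$ be the length of the cell in row $(u,a)$ and column $(v,b)$, and put
$$\Lambda_e=\sum_{a,b}\lambda^e_{ab},\qquad \delta_e=|\lambda^e_{01}-\lambda^e_{10}|,\qquad p_e=\big\lfloor\min\{\lambda^e_{01},\lambda^e_{10}\}/\ell\big\rfloor.$$
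Let $x_e,y_e\in A^{p_e}$ be the first $\ell p_e$ bits of the cells $01$ and $10$ of block $e$, respectively. Call all other bits *passive*.

Let the rows read $(x_e,y_e)$, and let the columns read a separate copy $(x'_e,y'_e)$. Insert the identity matrix to force the two to agree, and expand it by Lemma 1. This gives $Z=\sum_{\mathbf j}Z_{\mathbf j}$, where $\mathbf j=(j_e)$ ranges over all vectors with $0\le j_e\le p_e$. In $Z_{\mathbf j}$, block $e$ contributes the factor $E_{j_e}((x_e,y_e),(x'_e,y'_e))$. There are at most $(W+1)^{q^2}$ such vectors. Fix one of them and set
$$\rho=\sum_e(\delta_e+\ell j_e).$$

*Split.* Expand every $E_{j_e}$ by Lemma 1(a), and fix the sets $I_e$. For $i\notin I_e$ we have $y'_{e,i}=x_{e,i}$ and $x'_{e,i}=y_{e,i}$. The first of these digits is read only by row $(u,0)$ and column $(v,0)$. The second is read only by row $(u,1)$ and column $(v,1)$.

Now fix the digits $x_{e,i},y_{e,i}$ for $i\in I_e$, and fix the passive bits of the cells $01$ and $10$. In block $e$ this fixes at most $2\ell j_e+\delta_e+2\ell$ bits. No remaining bit is read in both layers, so the remaining sum is a product $Z^0Z^1$ of two grid sums. Cell $e$ of $Z^a$ has length $\lambda^e_{aa}+\ell p_e\le\lambda^e_{aa}+\lambda^e_{01}$. The squared weight of $Z^a$ is therefore at most
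$$\frac{q^2}4\sum_e2\big((\lambda^e_{aa})^2+(\lambda^e_{01})^2\big)\le\frac{W^2}2.$$

The number of choices for $I_e$ is at most
$$\sum_{I\subseteq[p_e]}2^{\ell(j_e-|I|)}=2^{\ell j_e}(1+2^{-\ell})^{p_e}\le2^{\ell j_e+2p_e2^{-\ell}}.$$
Since $\sum_e2p_e\le W$, the logarithm of the number of products is at most
$$\sum_e\big(3\ell j_e+\delta_e+2\ell+2p_e2^{-\ell}\big)\le3\rho+\ell q^2+W2^{-\ell}.$$

*Merge.* By Lemma 1(b),
$$E_{j_e}(z,z')=\sum_{\omega\in\Omega_{j_e}}P(z,\omega)\,\Gamma_{j_e}(\omega,\omega)\,P^{-1}(\omega,z'),$$
where the matrices are those for $p=p_e$. Replace block $e$ by one cell. It holds the passive bits of the block and the lexicographic rank of an element $\omega_e$ of $\Omega_{j_e}$. The new function of row $u$ is
$$\sum_{(x_e,y_e)_e}f_{(u,0)}\,f_{(u,1)}\prod_eP((x_e,y_e),\omega_e)\,\Gamma_{j_e}(\omega_e,\omega_e),\tag{1}$$
where $e$ ranges over the blocks in that row. The new function of column $v$ is
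$$\sum_{(x'_e,y'_e)_e}g_{(v,0)}\,g_{(v,1)}\prod_eP^{-1}(\omega_e,(x'_e,y'_e)),\tag{2}$$
where $e$ ranges over the blocks in that column. Both functions are zero if a rank is out of range. The new grid sum has value $Z_{\mathbf j}$.

The new cell needs only $\Lambda_e-s_e$ bits, where $s_e=\max\{0,\lfloor j_e^2/(2p_e)\rfloor-1\}$. From $s_e\ge j_e^2/(2p_e)-2$ and $\Lambda_e\ge2\ell p_e$ we get $\Lambda_es_e\ge\ell j_e^2-2\Lambda_e$. Also, $4\sum_{a,b}(\lambda^e_{ab})^2-\Lambda_e^2$ is the sum of the six squared differences of the four lengths, so it is at least $\delta_e^2$. Hence
$$(\Lambda_e-s_e)^2\le\Lambda_e^2-\Lambda_es_e\le4\sum_{a,b}(\lambda^e_{ab})^2-(\delta_e^2+\ell j_e^2)+2\Lambda_e.\tag{3}$$
Cauchy–Schwarz, applied within a block and then over the $q^2/4$ blocks, gives
$$\frac{q^2}4\sum_e(\delta_e^2+\ell j_e^2)\ge\frac{q^2}4\sum_e\frac{(\delta_e+\ell j_e)^2}{2\ell}\ge\frac{\rho^2}{2\ell}.$$
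Sum (3) over all blocks, multiply by $q^2/4$, and use $\sum_e\Lambda_e\le W$. This is the stated bound on $W'^2$. □

The algorithm splits when $\rho$ is small and merges when $\rho$ is large.

**Theorem 1** (cf. [8, 17]). *Let $q\ge16$ and $L\ge q^3$ be integers. Consider a grid sum of order $q$ in which every row and column has length at most $L$. Suppose that its functions take nonnegative integer values and can be evaluated in time $\tau$ and space $s$. Then its value can be computed deterministically in time $2^{O(qL\,\eta(q))}\tau^{O(1)}$ and space $(L+s)^{O(1)}$.*

Here the space bound $s$ includes the output of the evaluation.

*Proof.* **Step 1: balancing the cells.** We route the bits through intermediate rows and columns, in the manner of Valiant [18]. Index the rows and columns by $\mathbb Z_q$, and add a new row $h^*$ and a new column $h^*$ for each $h\in\mathbb Z_q$. Cut each $x_{uv}$ into $q$ chunks of length at most $\lceil\lambda_{uv}/q\rceil$, and empty the original cell. Place three copies of chunk $h$ in the cells
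$$(u,\,h^*),\qquad((h+u)^*,\,h^*),\qquad((h+u)^*,\,v).$$
The function of a new column is the indicator that the first and second copies in it agree. The function of a new row does the same for the second and third copies. Row $u$ applies $f_u$ to its first copies, and column $v$ applies $g_v$ to its third copies. The value of the grid sum is unchanged.

Each of the $3q^2$ cells in use receives one chunk from every cell of a single original row or column. Its length is thus at most $L/q+q\le2L/q$. Add empty rows and columns with constant function $1$ until the order is $Q=4^D$, where $D\ge4$ and $2q\le Q\le16q$. The weight is now at most $W_0=4QL$.

We compute the value modulo primes larger than $W_0$. If the function values have at most $\beta\le\min\{\tau,s\}$ bits, then the value is at most $2^{qL+2q\beta}$. So polynomially many primes of polynomial magnitude determine it by Chinese remaindering. Fix one such prime.

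**Step 2: the recursion.** Put $\ell=\lceil\log D\rceil$. A call with *budget* $d$ receives a grid sum of order $2^{D+d}$ and weight $W\le W_0$. The first call has $d=D$. Define the *potential* of a call as
$$\varphi=W\sqrt{\ell/d}.$$
If $d=3$ or $W\le DQ^2$, evaluate the sum directly from its at most $2^W$ summands. Otherwise apply Lemma 2. Split each term with $\rho\le2\varphi$, merge each of the other terms, and recurse with budget $d-1$.

In a merge we have $\rho^2/(2\ell)\ge2W^2/d$ and $Q^2W/2\le W^2/d$. Hence $W'^2\le(1-1/d)W^2$. The weight therefore decreases, and the new potential is at most $\varphi$.

In a split we have $W2^{-\ell}\le W/D\le\varphi$. The term therefore causes at most $2\cdot2^{7\varphi+\ell Q^2}$ calls. As $d\ge4$, each has potential at most $\varphi\sqrt{d/(2d-2)}\le0.82\varphi$.

Let $T$ be the total number of summands evaluated directly by a call and its descendants. Put $\kappa=Q^2(\log(W_0+1)+\ell+D)$. We claim that
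$$\log T\le40\varphi+d\kappa.\tag{4}$$
For a direct evaluation, $\log T\le W$. Moreover $W\le\sqrt3\,\varphi$ if $d=3$, and $W\le\kappa$ otherwise. For any other call, induction gives
$$\log T\le\kappa+\max\{40\varphi,\ 7\varphi+40\cdot0.82\varphi\}+(d-1)\kappa=40\varphi+d\kappa.$$
This proves (4).

At the first call, $\varphi\le W_0\sqrt{\ell/D}=O(qL\,\eta(q))$. Also $D\kappa=O(q^3\log W_0)$, which is $O(W_0\,\eta(q))$ because $W_0\ge q^4$. Thus $T=2^{O(qL\,\eta(q))}$. The number of calls is at most $DT$.

**Step 3: evaluating the functions.** We never store a table of a derived function. Every grid sum in the recursion has order at least $2^D$ and weight at most $W_0$. Its rows and columns therefore have length at most $R=W_02^{-D/2}$.

After a split, evaluating a function takes one evaluation in the parent call. After a merge, (1) or (2) has at most $2^{2R}$ summands, each of which takes two evaluations in the parent call. A rank is decoded by running through at most $2^{2R}$ pairs, and the coefficients $c_{j,I}$ are computed within the same bound up to polynomial factors.

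There are at most $D$ levels, so one evaluation costs $2^{O(DR+D)}(L\tau)^{O(1)}$. Since $D2^{-D/2}=O(D^{-1/2})$, we have $DR+D=O(qL\,\eta(q))$. This proves the time bound. All sums are traversed depth first, and each level stores polynomially many bits. This proves the space bound. □

## 4 Algorithms for Counting Subgraphs

In this section we express $\operatorname{inj}(F,G)$ through grid sums with short rows and columns. The rows embed small pieces of $F$, and the columns check that the images of the pieces are disjoint. We first describe this check.

Fix nonnegative integers $n_1,\dots,n_q$ with sum $k'\ge q$. Fix also positive integers $k_1,\dots,k_q\le\lceil k'/q\rceil$ with the same sum. A *packing* is a tuple $(X_1,\dots,X_q)$ of pairwise disjoint subsets of $[n]$ with $|X_i|=n_i$. A *profile* consists of the following data:

- integers $0=b_0<b_1<\dots<b_q\le n$, which define intervals $U_j=\{b_{j-1}+1,\dots,b_j\}$;
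- a matrix of integers $0\le r_{ij}\le|U_j|$ with row sums $n_i$ and column sums $k_j$.

There are at most $n^q(k'+1)^{q^2}$ profiles. An *array* for a profile is a family of sets $X_{ij}\subseteq U_j$ with $|X_{ij}|=r_{ij}$. Its column $j$ is *valid* if $X_{1j},\dots,X_{qj}$ are pairwise disjoint and one of them contains $b_j$.

**Lemma 3.** *Consider the pairs consisting of a profile and an array for it with all columns valid. Setting $X_i=\bigcup_jX_{ij}$ is a bijection from these pairs to the packings.*

*Proof.* Such a pair gives a packing, because the intervals are disjoint. The union $X$ of this packing has exactly $k_j$ elements in $U_j$, and the largest of them is $b_j$. So $b_j$ must be the $(k_1+\dots+k_j)$-th smallest element of $X$. Then $X_{ij}=X_i\cap U_j$ and $r_{ij}=|X_{ij}|$ are determined as well. Conversely, for any packing these formulas define a profile and an array with all columns valid. □

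For a fixed profile, we encode $X_{ij}$ by its lexicographic rank among the $r_{ij}$-subsets of $U_j$. This takes $\lceil\log\binom{|U_j|}{r_{ij}}\rceil$ bits and can be decoded in polynomial time. Any function that reads a rank out of range returns zero.

### 4.1 Patterns of Small Treewidth

**Lemma 4.** *Let $F$ have treewidth at most $t$, and let $q$ be an integer with $16\le q\le(k/t)^{1/4}$. Then $\operatorname{inj}(F,G)$ can be computed deterministically in polynomial space and in time*
$$\Big(\frac{qn}k\Big)^{O(k\,\eta(q))}\cdot n^{O(qt)}\cdot\min\big\{k^{O(k/q)},\,k^{O(t\log k)}\big\}.$$

*Proof.* Take the set $S$ from Proposition 1. Greedily pack the components of $F-S$ into vertex sets $V_1,\dots,V_q$ of size at most $2k/q$. No edge joins two different sets $V_i$. Put $n_i=|V_i|$. Since $|S|\le2qt\le2k/q^3$, we have $k'=k-|S|\ge k/2\ge q$, so Lemma 3 applies.

Enumerate the $n^{O(qt)}$ injective homomorphisms $g$ from $F[S]$ to $G$. For a set $X$ of $n_i$ vertices disjoint from $g(S)$, let $\alpha_i(X)$ count the bijections $V_i\to X$ that extend $g$ to a homomorphism of $F[S\cup V_i]$. If $X$ meets $g(S)$, put $\alpha_i(X)=0$. The number of injective homomorphisms of $F$ that extend $g$ is
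$$\sum_{\text{packings }(X_1,\dots,X_q)}\ \prod_{i=1}^q\alpha_i(X_i).\tag{5}$$

By Lemma 3, (5) is a sum of grid sums, one for each profile. Cell $(i,j)$ encodes $X_{ij}$. The function of row $i$ is $\alpha_i(\bigcup_jX_{ij})$, and the function of column $j$ is the indicator that the column is valid.

To bound the lengths of row $i$ and column $j$, note that
$$\prod_j\binom{|U_j|}{r_{ij}}\le\binom{qn}{n_i}\qquad\text{and}\qquad\prod_i\binom{|U_j|}{r_{ij}}\le\binom{qn}{k_j}.$$
Both $n_i$ and $k_j$ are at most $2k/q$, and rounding adds at most $q$ bits. So every row and column has length at most
$$q+\frac{2k}q\log\frac{eq^2n}{2k}\ \le\ L:=\Big\lceil\frac{7k}q\log\frac{qn}k\Big\rceil.$$
We have $L\ge k/q\ge q^3$, as Theorem 1 requires.

The edges between $S$ and $V_i$ only impose lists on the vertices of $V_i$. By Proposition 2, all functions can therefore be evaluated in polynomial space and in time
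$$\tau=2^{2k/q}\min\{k^{2k/q},\,k^{O(t\log k)}\}\,n^{O(1)}.$$
Theorem 1 evaluates each grid sum in time $(qn/k)^{O(k\eta(q))}\tau^{O(1)}$. The number of profiles is at most $n^q(k+1)^{\sqrt k}$. Both $(k+1)^{\sqrt k}$ and $2^{O(k/q)}$ are $2^{O(k\eta(q))}$, and the lemma follows. □

Choosing $q$ as large as possible gives our main theorem.

**Theorem 2.** *Let $F$ be a $k$-vertex graph of treewidth at most $t$, and let $G$ be an $n$-vertex graph. Then #SUBGRAPH ISOMORPHISM can be solved deterministically in time $n^{O(k\,\eta(k/t))}$ and polynomial space. The implied constants are absolute.*

*Proof.* Let $q=\lfloor(k/t)^{1/4}\rfloor$. If $q<16$, then $\eta(k/t)=\Omega(1)$ and we try all maps. Otherwise apply Lemma 4. We have $qn/k\le n$ and $qt\le k/q=O(k\eta(q))$, and also $\eta(q)=O(\eta(k/t))$. So $\operatorname{inj}(F,G)$ is computed in the stated time. As $k\le n$, the same holds for $\operatorname{inj}(F,F)$. Return the quotient. □

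When $n/k$ grows slowly, a smaller $q$ is better.

**Theorem 3.** *Let $F$ be a $k$-vertex graph of treewidth at most $t\le\sqrt k$, let $G$ have $n\ge2k$ vertices, and put $\nu=\min\{k,n/k\}$. Then #SUBGRAPH ISOMORPHISM can be solved deterministically in time $\binom nk^{O(\eta(\nu))}$ and polynomial space.*

*Proof.* Let $q=\lfloor\nu^{1/8}\rfloor$, so that $q\le(k/t)^{1/4}$. If $q<16$, then $\eta(\nu)=\Omega(1)$. In this case apply Proposition 2 to every $k$-subset of $V(G)$. This takes time $\binom nk2^{O(k)}n^{O(1)}=\binom nk^{O(1)}$.

Otherwise apply Lemma 4. Since $q\le n/k$, its first factor is $(n/k)^{O(k\eta(\nu))}$. Since $\log n\le2\log k\cdot\log(n/k)$, the logarithm of its other factors is
$$O(qt\log n+t\log^2k)=O\big(k^{5/8}\log^2k\cdot\log(n/k)\big)=O\big(k\,\eta(\nu)\log(n/k)\big).$$
Now use $(n/k)^k\le\binom nk$. In both cases, the same procedure with the same $q$ computes $\operatorname{inj}(F,F)$ within the same bound. □

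### 4.2 Patterns with Few Edges

A sparse pattern need not have a small separator. We therefore let the pieces overlap, and use extra columns to check that they agree. We state the result for weighted sums, which Section 5 also needs.

**Lemma 5.** *Let $S_1,\dots,S_r$ be nonempty sets with union $Y$, such that $\sum_a|S_a|\le m$ and $|S_a|\le\max\{2,\sqrt m\}$ for all $a$. Let $h_a:[n]^{S_a}\to\mathbb Z_{\ge0}$ be given by tables with $\beta$-bit entries. Consider*
$$\sum_{\phi}\prod_{a=1}^rh_a(\phi|_{S_a}),$$
*taken either over all maps $\phi:Y\to[n]$ or over the injective ones. Each of these two sums can be computed in time $n^{O(m\,\eta(m))}\beta^{O(1)}$, with working space polynomial in $m$, $n$ and $\beta$.*

*Proof.* Let $q=\lfloor m^{1/4}\rfloor$. If $q<16$ or $|Y|<q$, try all maps. Otherwise, greedily pack the sets $S_a$ into $q$ groups, each of total size at most $m/q+\sqrt m\le2m/q$. Let $B_i$ be the union of group $i$. Next give each element of $Y$ a size equal to the number of sets $B_i$ that contain it. Greedy packing partitions $Y$ into $C_1,\dots,C_q$ such that
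$$\sum_i|B_i\cap C_j|\le m/q+q\le2m/q\qquad\text{for every }j.$$

Let cell $(i,j)$ encode a map $B_i\cap C_j\to[n]$, using $\lceil\log n\rceil$ bits per element. Invalid encodings get value zero. Row $i$ thus specifies a map $\phi_i:B_i\to[n]$. Its function is the product of the values $h_a(\phi_i|_{S_a})$ over group $i$. The function of column $j$ is the indicator that its maps agree wherever their domains overlap. This grid sum equals the sum over all maps.

For the sum over injective maps, partition $Y$ into sets $V_i\subseteq B_i$, and put $n_i=|V_i|$ and $k'=|Y|$. For each profile, form a grid sum as follows. Add $q$ columns that encode an array $(X_{ij})$ and test its columns for validity. Multiply the function of row $i$ by the indicator that $\phi_i$ maps $V_i$ bijectively onto $\bigcup_jX_{ij}$. Add $q$ empty rows with function $1$ to make the grid square. By Lemma 3, an injective $\phi$ is counted for exactly one profile and one array, and no other $\phi$ is counted.

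In both constructions the order is at most $2q$, and all rows and columns have length at most $L=\lceil8m/q\rceil\lceil\log n\rceil\ge(2q)^3$. There are at most $n^q(m+1)^{q^2}=n^{O(m\eta(m))}$ profiles. Apply Theorem 1. □

**Theorem 4.** *Let $F$ be a graph with $m$ edges and no isolated vertices, and let $G$ be an $n$-vertex graph. Then #SUBGRAPH ISOMORPHISM can be solved deterministically in time $n^{O(m\,\eta(m))}$ and polynomial space.*

*Proof.* Apply Lemma 5 with $2m$ in place of $m$. Let the sets $S_a$ be the edges of $F$, and let every $h_a$ be the adjacency matrix of $G$. The sum over injective maps is $\operatorname{inj}(F,G)$. Compute $\operatorname{inj}(F,F)$ in the same way and divide. □

## 5 Algorithm for Finding a Subgraph

The decision algorithm of Fomin et al. [12] evaluates a polynomial that lists all homomorphisms from $F$ to $G$. It proceeds along a tree decomposition and enumerates all images of each bag. For sparse bags, Lemma 5 can replace this enumeration.

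For $m\ge4$, call a tree decomposition of $F$ *$m$-sparse* if every bag $B$ satisfies two conditions. First, its intersection with each adjacent bag has at most $\sqrt m$ vertices. Second, the distinct sets among these intersections have total size at most $m-|B|-2|E(F[B])|$.

For example, if every block of $F$ has $O(t)$ edges, then the blocks are the bags of an $O(t)$-sparse decomposition. This includes arbitrarily large patterns obtained by gluing bounded-degree expanders on $\Theta(t)$ vertices at cut vertices. Their treewidth is $\Theta(t)$, and the next theorem finds them in time $2^kn^{o(t)}$.

**Theorem 5.** *Let $F$ be a $k$-vertex graph, given with an $m$-sparse tree decomposition that has $O(k)$ nodes. Then SUBGRAPH ISOMORPHISM can be solved in time $2^kn^{O(m\,\eta(m))}$ by a randomized algorithm with one-sided error.*

*Proof.* We use the sieve of Koutis and Williams (see [19]), in the labelled form of [5]. Work over $\mathbb K=\mathrm{GF}(2^b)$, where $b=\lceil\log8k\rceil$. Take variables $z_{uv}$ and $y_{vc}$ for $u\in V(F)$, $v\in V(G)$ and $c\in[k]$. For $J\subseteq[k]$ put $w_J(u,v)=z_{uv}\sum_{c\in J}y_{vc}$. With $\phi$ ranging over the homomorphisms from $F$ to $G$,
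$$\sum_{J\subseteq[k]}\sum_\phi\prod_uw_J(u,\phi(u))=\sum_\phi\Big(\prod_uz_{u\phi(u)}\Big)\det\big(y_{\phi(u)c}\big)_{u,c}.\tag{6}$$
Indeed, a labelling $V(F)\to[k]$ that misses $i$ labels occurs for $2^i$ sets $J$. In characteristic two only the bijections survive, and they sum to the determinant.

The determinant is a nonzero polynomial exactly when $\phi$ is injective, and different maps $\phi$ have different monomials in $z$. So (6) is nonzero exactly when $G$ contains a copy of $F$. Its degree is then $2k$. By the Schwartz–Zippel lemma, it is in that case nonzero at a random point with probability at least $3/4$.

It remains to evaluate the inner sum on the left of (6), for a fixed point and a fixed $J$. Root the decomposition. For a node $x$, let $B_x$ be its bag, and let $A_x$ be its intersection with the parent bag (empty at the root). Let $V_x$ be the union of the bags in the subtree at $x$. For $\psi:A_x\to[n]$, let $M_x(\psi)$ be the sum of $\prod_{u\in V_x\setminus A_x}w_J(u,\phi(u))$ over the homomorphisms $\phi$ of $F[V_x]$ that extend $\psi$. We want the single value at the root.

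The value $M_x(\psi)$ is a sum, over all maps $B_x\to[n]$, of a product of the following factors:

- for each $u\in A_x$, the indicator that $u$ is mapped to $\psi(u)$;
- for each $u\in B_x\setminus A_x$, the weight $w_J(u,\cdot)$;
- for each edge of $F[B_x]$, the indicator that it is mapped to an edge;
- for each child $x'$ of $x$, the table $M_{x'}$.

Multiply together the tables of children with the same set $A_{x'}$, and take out the tables with $A_{x'}=\emptyset$ as scalars. By $m$-sparsity, the sets on which the remaining factors depend satisfy the conditions of Lemma 5.

That lemma is stated for integers. Represent elements of $\mathbb K$ by polynomials in $\xi$ of degree less than $b$ with coefficients $0$ and $1$. Over $\mathbb Z[\xi]$, the required sum has nonnegative coefficients that are at most $(nb)^m$. Substitute $\xi=(nb)^m+1$, apply Lemma 5, read off the coefficients as digits, and reduce to $\mathbb K$.

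Each table has at most $n^{\sqrt m}$ entries. There are $O(k)$ tables for each of the $2^k$ sets $J$, which gives the stated time. □

## 6 Conclusion

We have shown that $k$-vertex patterns of treewidth $o(k)$ can be counted exactly in time $n^{o(k)}$, and patterns with $m$ edges in time $n^{o(m)}$, both in polynomial space. Unless $\mathrm{FPT}=\#\mathrm W[1]$, the exponent must be unbounded even for paths [11], but its true growth rate is open.

For finding a pattern of fixed treewidth, the method does not beat $2^k$. Dividing the pattern into $q$ pieces costs about $\log q$ bits per vertex in Lemma 4, while Theorem 1 saves only a factor of about $\sqrt{\log q}$. Is there an $\varepsilon>0$ such that SUBGRAPH ISOMORPHISM can be solved in time $(2-\varepsilon)^kn^{O(t)}$?

## References

1. Ajaykrishnan E S, D. Lokshtanov, S. Saurabh, J. Xue. After ETH: Subexponential parameterized algorithms for undirected paths and cycles. arXiv:2612.13406, 2026.
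2. J. Alman, R. Williams. Probabilistic rank and matrix rigidity. STOC 2017.
3. O. Amini, F. V. Fomin, S. Saurabh. Counting subgraphs via homomorphisms. ICALP 2009.
4. A. Björklund, T. Husfeldt, P. Kaski, M. Koivisto. Counting paths and packings in halves. ESA 2009.
5. A. Björklund, T. Husfeldt, P. Kaski, M. Koivisto. Narrow sieves for parameterized paths and packings. *J. Comput. Syst. Sci.* 87, 2017.
6. A. Björklund, P. Kaski, Ł. Kowalik. Counting thin subgraphs via packings faster than meet-in-the-middle time. arXiv:1306.4111, 2013.
7. É. Bonnet, Y. Iwata, B. M. P. Jansen, Ł. Kowalik. Fine-grained complexity of $k$-OPT in bounded-degree graphs for solving TSP. arXiv:1908.09325, 2019.
8. Claude (Anthropic). A $2^{o(n)}$ time algorithm for 3-SAT. Manuscript, October 2026.
9. R. Curticapean, H. Dell, D. Marx. Homomorphisms are a good basis for counting small subgraphs. STOC 2017.
10. N. Fischer. The Hyperclique Hypothesis is false. arXiv:2611.03880, 2026.
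11. J. Flum, M. Grohe. The parameterized complexity of counting problems. *SIAM J. Comput.* 33, 2004.
12. F. V. Fomin, D. Lokshtanov, V. Raman, B. V. R. Rao, S. Saurabh. Faster algorithms for finding and counting subgraphs. arXiv:0912.2371, 2009.
13. S. Gaspers. Path decompositions of sparse graphs via Gaussian sweeps and faster exponential algorithms. arXiv:2611.05146, 2026.
14. T. Koana, S. Kumabe. On problems exactly as hard as FPT = W[1]. arXiv:2612.10657, 2026.
15. T. Koana, S. Kumabe, J. Nederlof. Subexponential-time algorithms for $k$-Set Cover and Hamiltonicity via containers. arXiv:2612.05927, 2026.
16. R. Majdoddin. Lowered crossover points of Anthropic's subexponential 3-SAT algorithm. arXiv:2610.41622, 2026.
17. OpenAI. The Exponential Time Hypothesis is false. Preprint, October 2026.
18. L. G. Valiant. A scheme for fast parallel communication. *SIAM J. Comput.* 11, 1982.
19. R. Williams. Finding paths of length $k$ in $O^*(2^k)$ time. *Inf. Process. Lett.* 109, 2009.

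## 7 Appendix

### 7.1 Proof of Proposition 1

Root a tree decomposition of width at most $t$, and declare all vertices *live*. While more than $k/q$ vertices are live, choose a lowest node $x$ such that the bags of its subtree contain more than $k/q$ live vertices. Add the bag of $x$ to $S$, and declare all vertices in the bags of that subtree dead. There are fewer than $q$ rounds, so $|S|\le q(t+1)$.

Let $C$ be a component of $F-S$. If all its vertices are live at the end, then $|C|\le k/q$. Otherwise, let $x$ be the node chosen in the first round in which a vertex of $C$ dies. The nodes whose bags meet $C$ form a connected set that avoids $x$ and meets the subtree at $x$. They therefore lie in the subtree of a single child of $x$. All of $C$ was live before this round, so $|C|\le k/q$ by the choice of $x$.

Thus $S$ exists, and it can be found by trying all sets of at most $q(t+1)$ vertices. □

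### 7.2 Proof of Proposition 2

Trying all maps gives the first bound. For the second, let $h(Y)$ be the number of homomorphisms from $F'$ to $G[Y]$ that respect the lists. By inclusion–exclusion, the required number is $\sum_{Y\subseteq X}(-1)^{|X\setminus Y|}h(Y)$.

To compute $h(Y)$, apply Proposition 1 with $q=2$. Try the $k^{O(t)}$ maps from the separator to $Y$, and discard those that violate a list or an edge. For each remaining map, update the lists of the other vertices, recurse on the components, and multiply the results. The recursion has depth $O(\log k)$, and each call makes $k^{O(t)}$ recursive calls. It therefore takes time $k^{O(t\log k)}$ and polynomial space. □
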